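\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\C{\mathbb{C}}\def\R{\mathbb{R}}
\def\P{\mathbb{P}}\def\HH{\mathbb{H}}\def\O{\mathcal{O}}
\def\SL{\mathrm{SL}}\def\N{\mathrm{N}}\def\Ei{\mathrm{E}_1}
\def\fa{\mathfrak{a}}\def\fb{\mathfrak{b}}\def\fd{\mathfrak{d}}\def\fp{\mathfrak{p}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title{Heights of Ceresa cycles of cyclic plane quartics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Beilinson--Bloch height of the modified diagonal cycle of the Fermat quartic equals $3\pi L'(\psi^3,2)/2\Omega^3$, where $\psi$ is a Hecke character of $\Q(i)$ and $\Omega=\Gamma(1/4)^2/4\sqrt{\pi}$. This is the leading term formula predicted by Beilinson and Bloch for the example that Bloch studied in 1984. We also prove a formula of Gross--Zagier type for infinitely many other plane quartics $y^4=q(x)$. Both results come from identifying the height with the pairing of two Latt\`es maps, and this pairing with an automorphic Green function.
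\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $C$ be a smooth projective curve of genus $g\geq 2$ over a number field, with Jacobian $J$. Let $\Delta_{GS}(C)\in \mathrm{CH}^2(C^3)\otimes\Q$ be the modified diagonal cycle \cite{GS} based at $K_C/(2g-2)$. This paper is about its Beilinson--Bloch height
\[
h(C):=\langle \Delta_{GS}(C),\Delta_{GS}(C)\rangle,
\]
normalized so as not to depend on the number field. The conjectures of Beilinson \cite{Beilinson} and Bloch \cite{Bloch} tie such heights to derivatives of $L(\mathrm{H}^3(J),s)$ at $s=2$.

The first test case for these conjectures was the Fermat quartic $x^4+y^4=1$. Its $L$-function is the product of nine shifted $L$-functions of elliptic curves of analytic rank zero and of the Hecke $L$-function $L(\psi^3,s)$. Here $\psi$ sends an odd ideal of $\Z[i]$ to its generator $a+bi$ with $a\equiv 1\bmod 4$ and $b$ even. Bloch showed that $L(\psi^3,2)=0$ and that the Ceresa cycle has infinite order \cite{Bloch}. The conjectures then predict that $L'(\psi^3,2)$ is a rational multiple of $h(C)\Omega^3/\pi$, where
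\[
\Omega:=\int_0^\infty\frac{dx}{\sqrt{x^4+1}}=\frac{\Gamma(1/4)^2}{4\sqrt\pi}.
\]
Our first result confirms this and determines the multiple.

\begin{theorem}\label{thm:fermat}
If $C$ is the Fermat quartic, then
\[
h(C)=\frac{3\pi}{2\Omega^3}\,L'(\psi^3,2).
\]
\end{theorem}

In other words, the conjectural leading term formula holds with the regulator of the line spanned by $\Delta_{GS}(C)$. The conjectures also assert that the relevant Chow group has rank one, and we do not prove this.

The Fermat quartic belongs to a one-parameter family. For $j\in\overline{\Q}$, let
\[
C_j\colon y^4=q(x),
\]
where $q$ is a separable quartic such that $y^2=q(x)$ has invariant $j$. The Fermat quartic is $C_{1728}$. Our second result treats infinitely many other members.

Let $p\equiv 7\bmod 8$ be a prime and let $K=\Q(\sqrt{-p})\subset\C$, with ring of integers $\O$, class number $h_K$ and quadratic character $\chi_K$. Write $2\O=\fp\bar\fp$ and let $\varepsilon$ be the nontrivial character of $(\O/\fp^2)^\times$. There are $h_K$ Hecke characters $\chi$ of conductor $\fp^2$ with $\chi(\alpha\O)=\varepsilon(\alpha)\alpha$. Let $f=\eta(4\tau)^6=\sum c(m)q^m$, and put
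\[
L(f,\chi,s):=(1-2^{3-2s})L(2s-3,\chi_K)\sum_{\fb}\chi(\fb)c(\N\fb)\N\fb^{-s}.
\]
This is the Hecke $L$-function of the character $(\psi^2\circ\N)(\chi\circ\N)$ of $K(i)$. Its Hodge type is that of the part of $\mathrm{H}^3(J)$ that carries the cycle when $j=j(\O)$.

\begin{theorem}\label{thm:heegner}
The function $\sum_\chi L(f,\chi,s)$ vanishes at $s=2$, and for $j=j(\O)$ we have
\[
h(C_j)=\frac{3\pi\sqrt p}{2h_K^2\Omega^4}\sum_\chi L'(f,\chi,2).
\]
\end{theorem}

For $p=7$ the curve $C_{-3375}$ is defined over $\Q$, and its height is given by a single derivative.

Both theorems are proved in \S\ref{sec:proof}. They rest on a formula that does not require complex multiplication. We will see that
\begin{equation}\label{eq:mu}
d\mu:=\frac{6\pi^4}{\Omega^4}\,|\eta(\tau)|^{12}\,y\,dx\,dy
\end{equation}
is a probability measure on $\SL_2(\Z)\backslash\HH$. Let $U(j):=\int\log|j-j(\tau)|\,d\mu(\tau)$ be its potential.

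\begin{theorem}\label{thm:potential}
Let $j$ be an algebraic integer with $|j|_v>|256|_v$ at every place $v$ above $2$. Then $h(C_j)>0$ and
\[
4h(C_j)=\sum_{v\mid\infty}U(j_v)+\sum_{v\mid 2}\log|j|_v.
\]
\end{theorem}

See \S\ref{subsec:notation} for the weights in these sums. The positivity has an analytic consequence.

\begin{corollary}\label{cor:nonvanishing}
For every prime $p\equiv 7\bmod 8$, at least one of the derivatives $L'(f,\chi,2)$ is nonzero.
\end{corollary}

\subsection{Relation with Ceresa cycles}
The Ceresa cycle $\kappa(C)=[C]-(-1)^*[C]$ is torsion exactly when $\Delta_{GS}(C)$ vanishes, and their heights are proportional \cite[\S1.5]{Zhang10}. In the normalization of \cite[(1.1)]{dJS}, the height of $\kappa(C)$ is $\frac23h(C)$. Theorem \ref{thm:fermat} then reads
\[
L'(\psi^3,2)=\frac{\Omega^3}{\pi}\,\langle\kappa(C),\kappa(C)\rangle.
\]

\subsection{Summary of proof}
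By a theorem of S.~Zhang, $h(C)$ is a triple intersection number on $C\times C$. The curve $C_j$ has two independent maps to $A\colon y^2=x^3-x$, and an automorphism of order $4$ that acts through $[i]$ on both. We use the automorphisms to replace two factors of the triple product by a class whose curvature vanishes at every place. The product then collapses to an intersection number on the diagonal, namely the pairing of the Latt\`es map of $A$ with a rescaled copy of itself.

The archimedean part of this pairing is the potential of the law of $x(P_2)/x(P_1)$, for random points $P_1,P_2\in A(\C)$. This law is the Petersson measure of $\eta^6$, and Theorem \ref{thm:potential} follows.

Next we write $U$ as a sum over a congruence subgroup, using the Bergman kernel in weight $3$. At a CM point, the same sum occurs in the first Fourier coefficient of a weight $2$ theta series times the derivative of a weight $1$ Eisenstein series. The method of Gross and Zagier \cite[Chapter IV]{GZ} converts that coefficient into the derivative of an $L$-function.

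\subsection{Previous results}
Harris \cite{Harris} showed that the Ceresa cycle of the Fermat quartic is not algebraically trivial, shortly before Bloch's work. Buhler, Schoen and Top \cite{BST} compared cycles with $L$-functions for many quartics whose Jacobian is isogenous to a cube. De Jong \cite{deJong} showed that $h(C)$ is unbounded on plane quartics over $\Q$. The technique of using automorphisms to confine the cycle to a small part of $\mathrm{H}^3(J)$ was applied to heights by Laga and Shnidman \cite{LS}. For their curves that part comes from an elliptic curve, and the height is a N\'eron--Tate height up to a constant. For $C_j$ it contains $\mathrm{H}^{3,0}(J)$.

For modular and Shimura curves, a formula for the height was conjectured by Gross and Kudla \cite{GK} and in greater generality by Yuan, S.~Zhang and W.~Zhang \cite{YZZ}. The Fermat quartic is $X_0(64)$, but the ramification hypotheses under which the formula is established in \cite{YZZ} exclude it. We use no modular parametrization of our curves.

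Theorems \ref{thm:fermat} and \ref{thm:heegner} are closer in spirit to height formulas for Heegner cycles \cite{Zhang97} and for the generalized Heegner cycles of \cite{BDP}. Lilienfeldt and Shnidman \cite{LiS} proved such a formula for forms of even weight and unramified characters. Here the weight is odd and the characters are ramified. The weight one Eisenstein series of \S\ref{subsec:heegner} is the one studied in \cite{GZ,KRY}, and the pairing of rational maps is that of Petsche, Szpiro and Tucker \cite{PST}. We know of no earlier infinite set of curves of fixed genus whose Ceresa cycles are not algebraically trivial and whose heights have been expressed through derivatives of $L$-functions.

\subsection{Further questions}
Theorem \ref{thm:heegner} computes a sum over $\chi$. To isolate a single term one would need the height pairings between distinct Galois conjugates of the cycle, which we do not compute. It would also be interesting to find the $2$-adic term in Theorem \ref{thm:potential} when $|j|_v\leq|256|_v$, and to treat the Klein quartic.

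\subsection{Notation and conventions}\label{subsec:notation}
\begin{itemize}
\item We work over a sufficiently large number field $k$. Heights and arithmetic intersection numbers are divided by $[k:\Q]$. Each $|\cdot|_v$ extends a standard absolute value of $\Q$, and sums over places carry the weights $[k_v:\Q_v]/[k:\Q]$. For $v\mid\infty$, we write $j_v$ for the image of $j$ in $\C$.
\item For $\tau=x+iy\in\HH$ we put $e(x)=e^{2\pi ix}$, $q=e(\tau)$ and $\theta_3(\tau)=\sum_{n}q^{n^2/2}$. We write $\nabla^2=y^2(\partial_x^2+\partial_y^2)$ and $T=\mat1101$.
\item In weight $3$, the Petersson product is $\langle G,G'\rangle_\Gamma=\int_{\Gamma\backslash\HH}G\overline{G'}\,y\,dx\,dy$.
\item We write $\chi_4$ for the nontrivial character modulo $4$, $\gamma_E$ for Euler's constant, and $\Ei(t)=\int_1^\infty e^{-tu}du/u$.
\end{itemize}

\section{Cyclic plane quartics}

We describe $C_j$ as a biquadratic cover of $\P^1$, and use this to study its reduction at $2$.

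\subsection{Definitions}\label{subsec:definitions}
Choose a root $r$ of the polynomial
\begin{equation}\label{eq:poly}
\Phi_j(X):=(X^4-X^2+1)^3-\frac{j}{256}X^4(1-X^2)^2.
\end{equation}
Then $\lambda=r^2$ is a Legendre parameter for $j$. Put $w=(1-r)/(1+r)$, so that $w\neq0,\pm1$. Let $C$ be the smooth projective curve given by
\[
y_1^2=x^3-x,\qquad y_2^2=(wx)^3-wx.
\]
The functions $t=y_2/y_1$ and $Y=y_1(t^2-w^3)/\sqrt{w^3-w}$ generate its function field and satisfy $Y^4=(t^2-w)(t^2-w^3)$. The roots of this quartic have cross-ratio $\lambda$, so $C\simeq C_j$. The covering group of $C_j\to\P^1$ is generated by
\[
\sigma(x,y_1,y_2)=(-x,iy_1,iy_2).
\]

Let $V\simeq(\Z/2)^2$ be the Galois group of $x\colon C\to\P^1$. It commutes with $\sigma$. The quotients by its three involutions are
\[
f_1=(x,y_1)\colon C\to A_1=A,\qquad f_2=(wx,y_2)\colon C\to A_2=A,\qquad f_3\colon C\to A_3=C/\sigma^2,
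\]
where $A$ is the curve $y^2=x^3-x$ and $A_3$ has invariant $j$. As double covers of the $x$-line, these three curves have branch sets
\[
B_1=\{0,\infty,\pm1\},\qquad B_2=\{0,\infty,\pm w^{-1}\},\qquad B_3=\{\pm1,\pm w^{-1}\}.
\]
Fix a point $o$ above $x=\infty$. It is a hyperflex fixed by $\sigma$, so $4o$ is canonical. We take $f_n(o)$ as the origin of $A_n$. Then $\sigma$ acts as $[i]$ on $A_1$ and $A_2$, and as $-1$ on $A_3$. Up to translation by $2$-torsion points, $V$ acts on $A_n$ through a sign character $\epsilon_n$. The $\epsilon_n$ are the three nontrivial characters of $V$.

\subsection{Stable reduction}
Let $v$ be a finite place. We use Berkovich analytifications over $\C_v$. The components of positive geometric genus in a semistable reduction of a curve correspond to the points of positive genus of its analytification. A genus one curve with good reduction has exactly one such point. Let $\xi_1\in\P^{1,\mathrm{an}}$ be the image under $x$ of this point of $A$.

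\begin{lemma}\label{lem:disc}
The point $\xi_1$ corresponds to a disc of radius $|2|_v$ with a center $x_0$ satisfying $|x_0|_v=1$.
\end{lemma}
\begin{proof}
This is clear if $v\nmid 2$, so let $v\mid 2$. The discriminant of $A$ is $2^6$. A good Weierstrass model therefore has coordinate $X$ with $x=u^2X+x_0$ and $|u^2|_v=|2|_v$, which gives the radius. The map $x\mapsto-1/x$ preserves $B_1$, so it fixes $\xi_1$. Hence $|x|=1$ at $\xi_1$, that is, $\max(|x_0|_v,|2|_v)=1$.
\end{proof}

\begin{proposition}\label{prop:reduction}
Let $j$ be as in Theorem \ref{thm:potential}. At every finite place, $\sigma$ preserves each component of positive geometric genus of the stable reduction of $C_j$.
\end{proposition}
\begin{proof}
If $v\nmid2$, then $\lambda$ and $1-\lambda$ are units, so the model $y^4=x(x-1)(x-\lambda)$ has good reduction.

Let $v\mid2$. The statement does not depend on the choice of $r$. If $\lambda$ and $1-\lambda$ were both units we would have $|j|_v\leq|256|_v$. So we may choose $r$ with $|1-\lambda|_v<1$. Then $|r|_v=1$ and $|1+r|_v<1$, so
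\[
|w-1|_v=|2r/(1+r)|_v>|2|_v.
\]
All three curves $A_n$ have good reduction. Let $\xi_n$ be the image in the $x$-line of the genus one point of $A_n$; it depends only on $B_n$. We have $\xi_2=w^{-1}\xi_1$, and this differs from $\xi_1$ by Lemma \ref{lem:disc}. The map $x\mapsto1/(wx)$ exchanges $B_1$ and $B_2$ and preserves $B_3$. It thus exchanges $\xi_1$ and $\xi_2$ and fixes $\xi_3$, so the three points are distinct.

There is a point of $C^{\mathrm{an}}$ of positive genus above each $\xi_n$. Since $C$ has genus $3$, there is exactly one above each and there are no others. The map $x\mapsto-x$ preserves each $B_n$, so $\sigma$ fixes these three points.
\end{proof}

\section{The height as a potential}

In this section we prove Theorem \ref{thm:potential}. We keep its hypotheses and the notation of \S\ref{subsec:definitions}.

\subsection{Background on heights}
We use adelically metrized line bundles \cite{Zhang95}, written additively and with $\Q$-coefficients. If $L_0,\dots,L_d$ are integrable on a projective variety of dimension $d$ and $s$ is a rational section of $L_0$, then \cite{CLT}
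\begin{equation}\label{eq:induction}
L_0\cdots L_d=(L_1\cdots L_d)|_{\operatorname{div}s}-\sum_v\int\log\|s\|_v\,c_1(L_1)_v\cdots c_1(L_d)_v.
\end{equation}
Suppose that the metrics at a finite place come from a normal model with reduced special fiber. Then the measure in \eqref{eq:induction} is a sum of point masses, one for each component of that fiber. The mass is the intersection number of $L_1,\dots,L_d$ on the component.

On a principally polarized abelian variety, let $\Theta$ be a symmetric theta bundle with its canonical metric, and put $\mathcal{P}=m^*\Theta-p_1^*\Theta-p_2^*\Theta$. This metrized bundle is additive in each variable. Let $P$ be the pullback of $\mathcal{P}_J$ to $C\times C$ under the embedding based at $o$. Its underlying bundle has divisor $o\times C+C\times o-D$, where $D$ is the diagonal.

\begin{theorem}[S.~Zhang {\cite[Theorem 2.3.5]{Zhang10}}]\label{thm:zhang}
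We have $h(C)=-P^3$.
\end{theorem}

\subsection{Reduction to Latt\`es maps}
Let $L_1$ be $\O_{\P^1}(1)$ with the canonical metric of the Latt\`es map of $A$, so that its pullback to $A$ is $2\Theta_A$. Let $L_2$ be the pullback of $L_1$ under $x\mapsto wx$.

\begin{proposition}\label{prop:lattes}
We have $h(C)=3L_1\cdot L_2$.
\end{proposition}
\begin{proof}
The elements of $V$ sum to zero on $J$, so $\sum_nf_n^*f_{n*}=2$. Therefore
\[
P=P_1+P_2+P_3,\qquad P_n:=\tfrac12(f_n\times f_n)^*\mathcal{P}_{A_n}.
\]
Put $Q_n=(1\times\sigma)^*P_n$, and note that $Q_3=-P_3$. For $g\in V$, pullback by $1\times g$ multiplies $P_n$ and $Q_n$ by $\epsilon_n(g)$. Intersection numbers are invariant under automorphisms. So a triple product of these bundles vanishes unless its indices are $1,2,3$, and moreover $P_1P_2P_3=-Q_1Q_2P_3$. It follows that
\begin{equation}\label{eq:PZ}
P^3=6P_1P_2P_3=3P\cdot(P_1P_2-Q_1Q_2).
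\end{equation}

We claim that $c_1(P_1)c_1(P_2)=c_1(Q_1)c_1(Q_2)$ at every place. At an archimedean place, $c_1(P_n)=\varphi_n+\bar\varphi_n$, where $\varphi_n$ is a multiple of $p_1^*\omega_n\wedge p_2^*\bar\omega_n$ and $\omega_n=f_n^*(dx/y)$. Then $c_1(Q_n)=-i\varphi_n+i\bar\varphi_n$ for $n=1,2$. As $\varphi_1\varphi_2=0$, both products equal $\varphi_1\bar\varphi_2+\bar\varphi_1\varphi_2$.

At a finite place, let $\mathcal{C}$ be the minimal regular model of $C$, which we may assume semistable. The maps $f_1,f_2$ extend to morphisms from $\mathcal{C}$ to the smooth model of $A$. So the four metrics come from the model $\mathcal{C}\times\mathcal{C}$. Let $X\times X'$ be a component of its special fiber. If $X'$ is rational, then $f_1$ and $f_2$ contract it. The four bundles are then pulled back from $X$, and both intersection numbers vanish. Otherwise $\sigma(X')=X'$ by Proposition \ref{prop:reduction}, so the two numbers are equal. This proves the claim.

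By the claim, the integrals cancel when we apply \eqref{eq:induction} to \eqref{eq:PZ}. The four bundles are trivial on $o\times C$ and $C\times o$. On the diagonal we have, for $n=1,2$,
\[
P_n|_D=\tfrac12f_n^*([2]^*\Theta_A-2\Theta_A)=f_n^*\Theta_A,\qquad Q_n|_D=\tfrac12f_n^*([1+i]^*\Theta_A-2\Theta_A)=0.
\]
Theorem \ref{thm:zhang} now gives $h(C)=3f_1^*\Theta_A\cdot f_2^*\Theta_A$. Finally, $x\colon C\to\P^1$ has degree $4$ and $x^*L_n=2f_n^*\Theta_A$.
\end{proof}

\subsection{The archimedean measure}
The period lattice of $dx/y$ on $A$ is square of side $2\sqrt2\,\Omega$. The archimedean curvature of $L_1$, which is the image of Haar measure on $A(\C)$, is therefore
\[
d\nu=\frac{d^2x}{4\Omega^2|x^3-x|}.
\]
Let $x_1,x_2$ be independent with law $\nu$. Put $w'=x_2/x_1$, $r'=(1-w')/(1+w')$ and $\lambda'=r'^2$, and let $j'$ be the $j$-invariant attached to $\lambda'$. We write $\mathbb{E}$ for expectation.

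\begin{lemma}\label{lem:measure}
The law of $j'$ is the measure $\mu$ of \eqref{eq:mu}. In particular
\begin{equation}\label{eq:norm}
\langle\eta^6,\eta^6\rangle_{\SL_2(\Z)}=\frac{\Omega^4}{6\pi^4}.
\end{equation}
Moreover, $\log|x_1|$, $\log|r'|$ and $\log|1\pm r'|$ have expectation zero.
\end{lemma}
\begin{proof}
Put $I(\lambda)=\int_\C d^2X/|X(X-1)(X-\lambda)|$. A M\"obius substitution gives
\[
\int_\C\frac{d^2x}{|(x^2-1)(w'^2x^2-1)|}=\frac{I(\lambda')}{|1+w'|^2}.
\]
So the law of $w'$ is
\[
\frac{I(\lambda')\,d^2w'}{16\Omega^4|w'||1+w'|^2}=\frac{I(\lambda')\,d^2r'}{16\Omega^4|1-r'^2|}.
\]
This is invariant under $r'\mapsto-r'$, and the law of $\lambda'$ is $I(\lambda')\,d^2\lambda'/32\Omega^4|\lambda'(1-\lambda')|$. For the modular function $\lambda=\lambda(\tau)$ we have the classical identities
\begin{equation}\label{eq:classical}
I(\lambda)=2\pi^2y|\theta_3|^4,\qquad d\lambda=\pi i\lambda(1-\lambda)\theta_3^4\,d\tau,\qquad\lambda(1-\lambda)\theta_3^{12}=16\eta^{12}.
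\end{equation}
Thus the law of $\lambda'$ is $\pi^4\Omega^{-4}|\eta|^{12}y\,dx\,dy$ on $\Gamma(2)\backslash\HH$, and its image on the $j$-line is $\mu$. The law of $\lambda'$ is invariant under $\lambda'\mapsto1/\lambda'$ and $\lambda'\mapsto1-\lambda'$, and $\nu$ is invariant under $x\mapsto1/x$. Together with the symmetry $r'\mapsto -r'$, this gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:potential}]
Let $\nu_v=c_1(L_1)_v$. For the section $1$ of $L_1$ with divisor $\infty$, we have
\[
-\log\|1\|_v(x)=\int\log|x-x_1|_v\,d\nu_v(x_1)+c_v,
\]
and $\sum_vc_v=0$ because $\infty$ has height zero. By \eqref{eq:induction} and the product formula,
\[
L_1\cdot L_2=\sum_v\iint\log|x_2-wx_1|_v\,d\nu_v(x_1)\,d\nu_v(x_2).
\]
At a finite place, $\nu_v$ is the point mass at $\xi_1$. By Lemma \ref{lem:disc}, the local term is
\[
\log\max(|1-w|_v,|2|_v,|2w|_v)=\log\max(|1-w|_v,|1+w|_v)=\log^+|r|_v+\log|1+w|_v.
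\]
At an infinite place we use $x_2-wx_1=x_1(r-r')(1+w)/(1+r')$. By Lemma \ref{lem:measure}, the local term is $\mathbb{E}\log|r_v-r'|+\log|1+w|_v$. Hence
\[
\tfrac13h(C_j)=\sum_{v\nmid\infty}\log^+|r|_v+\sum_{v\mid\infty}\mathbb{E}\log|r_v-r'|.
\]

Now add these identities over the twelve roots $r$ of \eqref{eq:poly}, counted with multiplicity. The Gauss norm of $\Phi_j$ is $\max(1,|j/256|_v)$, and $\Phi_j(r')=r'^4(1-r'^2)^2(j'-j)/256$. Using Lemma \ref{lem:measure} and the product formula for $256$, we get
\[
4h(C_j)=\sum_{v\nmid\infty}\log\max(|j|_v,|256|_v)+\sum_{v\mid\infty}U(j_v).
\]
Under our hypotheses this is the stated formula.

Finally, $L_1^2=L_2^2=0$, so $2L_1\cdot L_2=-(L_1-L_2)^2$. This is the sum over $v$ of the logarithmic energies of the measures $c_1(L_1)_v-c_1(L_2)_v$, which have mass zero. These energies are nonnegative. They are positive for $v\mid\infty$, since the two densities have different singular sets $B_1\neq B_2$.
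\end{proof}

\section{An automorphic Green function}

We now express $U(z):=U(j(z))$ as a sum over a congruence subgroup. For $\gamma=\mat abcd\in\SL_2(\Z)$ and $z=x+iy\in\HH$, write the $\R$-linear map $z\mapsto az+b$, $1\mapsto cz+d$ of $\C$ as $\zeta\mapsto\alpha\zeta+\beta\bar\zeta$. Then $|\alpha|^2-|\beta|^2=1$ and
\begin{equation}\label{eq:alpha}
\alpha=\alpha_\gamma(z)=\frac{(cz+d)(\gamma z-\bar z)}{2iy}=\frac{\tr\gamma}{2}+i\ell,\qquad\ell=\frac{c|z|^2+(d-a)x-b}{2y}.
\end{equation}
For a torsion-free subgroup $\Gamma\subset\SL_2(\Z)$ of finite index, put
\[
H_\Gamma(z):=\sum_{1\neq\gamma\in\Gamma}\tr(\gamma)\,F(|\alpha_\gamma(z)|^2),\qquad F(u):=\log\frac{u}{u-1}-\frac1u.
\]
The terms are $O(|\alpha|^{-3})$ for large $|\alpha|$. So the series converges absolutely to a smooth $\Gamma$-invariant function.

\begin{lemma}\label{lem:laplace}
We have $\nabla^2\big(\tr(\gamma)F(|\alpha|^2)\big)=-4\Re(\alpha^{-3})$.
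\end{lemma}
\begin{proof}
Put $t=\tr\gamma$ and $u=t^2/4+\ell^2$. One checks that $\nabla^2\ell=2\ell$ and $y^2(\ell_x^2+\ell_y^2)=u-1$. As $F'(u)=-1/(u^2(u-1))$, we find
\[
\nabla^2F(u)=4\ell^2(u-1)F''(u)+(2(u-1)+4\ell^2)F'(u)=\frac{6\ell^2-t^2/2}{u^3}.
\]
On the other hand $\Re(\alpha^{-3})=(t^3/8-3t\ell^2/2)/u^3$.
\end{proof}

\begin{lemma}\label{lem:cusp}
Let $y\to\infty$. If the stabilizer of $\infty$ in $\Gamma$ is generated by $T^4$, then
\[
H_\Gamma(z)=\pi y-4\log(\pi y)+2+o(1).
\]
If it is generated by $-T^2$, then $H_\Gamma(z)=-4\log y+O(1)$.
\end{lemma}
\begin{proof}
By \eqref{eq:alpha} we have $|\alpha|\geq|cz+d|\,|\Re(\gamma z)-x+iy|/2y$. We sum first over the translates $T^n\gamma$ and then over $(c,d)$. This shows that the terms with $c\neq0$ contribute $O(y^3\cdot y^{-2}\cdot y^{-2})=o(1)$. For the remaining terms, put
\[
S(Y):=4\sum_{n\geq1}F\Big(1+\frac{n^2}{Y^2}\Big)=4\log\frac{\sinh\pi Y}{\pi Y}-2(\pi Y\coth\pi Y-1).
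\]
Then $S(Y)=2\pi Y-4\log(2\pi Y)+2+o(1)$. The terms with $c=0$ sum to $S(y/2)$ in the first case, and to $2S(y/2)-S(y)$ in the second.
\end{proof}

We need two groups: $\Gamma(4)$, and
\[
\Gamma':=\left\{\mat abcd\in\Gamma(2):a\equiv d\equiv1,\ b\equiv c\bmod4\right\}\supset\Gamma(4).
\]
Their images in $\mathrm{PSL}_2(\Z)$ have index $N=24$ and $N=12$. The form $\eta^6$ has a simple zero at each cusp of $\Gamma(4)$ and no other zeros, so it spans $S_3(\Gamma(4))$. It changes sign under $\mat1201$ and $\mat1021$, and $\Gamma'$ consists of the words of even length in these matrices. So $\eta^6$ also spans $S_3(\Gamma')$.

The cusps of $\Gamma(4)$, and the cusps $0,\infty$ of $\Gamma'$, are of the first type in Lemma \ref{lem:cusp}. The other two cusps of $\Gamma'$ lie over the cusp $1$ of $\Gamma(2)$. They are of the second type, since $\mat1{-2}2{-3}\in\Gamma'$.

\begin{proposition}\label{prop:green}
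For all $z\in\HH$,
\begin{align*}
H_{\Gamma(4)}(z)+\tfrac16U(z)&=2-4\log\big(\pi y|\eta(z)^4|\big),\\
H_{\Gamma'}(z)+\tfrac13U(z)&=2-4\log\big(\pi y|\eta(z)^5/\theta_3(z)|\big).
\end{align*}
\end{proposition}
\begin{proof}
Let $\Gamma$ be either group, and put $m(z)=y^3|\eta|^{12}/\langle\eta^6,\eta^6\rangle_{\SL_2(\Z)}$. Then $\nabla^2U=2\pi m$. The series for the Bergman kernel of $S_3(\Gamma)$, restricted to the diagonal, reads
\[
\sum_{\gamma\in\Gamma}\alpha_\gamma(z)^{-3}=2\pi m(z)/N.
\]
By Lemma \ref{lem:laplace}, $\nabla^2H_\Gamma=4-8\pi m/N$. So both sides of each identity are $\Gamma$-invariant and have Laplacian $4$.

It remains to compare them at the cusps. On the $j$-line, $\mu$ has density $O(|j|^{-5/2}\log|j|)$ near infinity. Hence $U(z)=\log|j(z)|+o(1)=2\pi y+o(1)$. Also $\log|\eta|=-\pi y/12+o(1)$. In the coordinate at a cusp, $\log|\theta_3/\eta|$ is $\pi y/12+o(1)$ at $0$ and $\infty$, and $-\pi y/6+O(1)$ at the cusps over $1$. By Lemma \ref{lem:cusp}, the difference of the two sides is bounded at every cusp and tends to $0$ at $\infty$. Being harmonic, it vanishes.
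\end{proof}

\section{Proof of main theorems}\label{sec:proof}

In \S\ref{subsec:projection} we prove a lemma on holomorphic projection. We apply it to the Fermat quartic in \S\ref{subsec:fermat} and to the curves $C_{j(\O)}$ in \S\ref{subsec:heegner}.

\subsection{Holomorphic projection}\label{subsec:projection}
Let $K$ be an imaginary quadratic field of discriminant $-d$. For each ideal class $[\fa]$, choose $z_\fa\in\HH$ such that $\Z z_\fa+\Z$ is homothetic to $\fa$. Put
\[
\Lambda(s)=(d/\pi)^{(s+1)/2}\,\Gamma(\tfrac{s+1}2)L(s,\chi_K)=\Lambda(1-s),\qquad\kappa_K:=4\Lambda'(1)/\Lambda(1).
\]
Kronecker's limit formula gives
\begin{equation}\label{eq:kronecker}
\kappa_K=2\gamma_E-2\log4\pi-\frac4{h_K}\sum_{[\fa]}\log\big(\Im(z_\fa)|\eta(z_\fa)|^4\big).
\end{equation}

\begin{lemma}\label{lem:projection}
Suppose that the cusp forms of weight $3$ on $\Gamma_0(M)$ with a given unitary character are the multiples of $g=q^\delta+\cdots$. Let $G$ be a smooth function that transforms like $g$ and decays rapidly at the cusps. Write its coefficient of $e(\delta x)$ as $e^{-2\pi\delta y}G_\delta(y)$. If $G_\delta=0$, then $\langle G,g\rangle=0$. If
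\[
G_\delta(y)=2\log(16\delta y)+\kappa_K-\sum_nc_n\Ei(4\pi\delta(u_n-1)y),
\]
where $u_n>1$ and $\sum|c_n|F(u_n)<\infty$, then
\[
\frac{\langle G,g\rangle}{\langle g,g\rangle}=2-\frac4{h_K}\sum_{[\fa]}\log\big(\pi\Im(z_\fa)|\eta(z_\fa)|^4\big)-\sum_nc_nF(u_n).
\]
\end{lemma}
\begin{proof}
The Poincar\'e series attached to $q^\delta$ is a nonzero multiple of $g$. Unfolding it against $G$ and against $g$ gives
\[
\frac{\langle G,g\rangle}{\langle g,g\rangle}=\int_0^\infty G_\delta\Big(\frac t{4\pi\delta}\Big)te^{-t}\,dt.
\]
Now use \eqref{eq:kronecker} and the integrals
\[
\int_0^\infty te^{-t}\log t\,dt=1-\gamma_E,\qquad\int_0^\infty te^{-t}\Ei((u-1)t)\,dt=\int_1^\infty\frac{dx}{x(1+(u-1)x)^2}=F(u).\qedhere
\]
\end{proof}

The Fourier coefficients of weight one Eisenstein series involve the functions
\[
W_t(y,s):=y^s\int_\R(x+iy)^{-1}|x+iy|^{-2s}e(-tx)\,dx.
\]
By \cite[Chapter IV, \S3]{GZ} we have $W_0=-i\sqrt\pi\,y^{-s}\Gamma(s+\frac12)/\Gamma(s+1)$, and for $t<0$
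\begin{equation}\label{eq:whittaker}
W_t(y,0)=0,\qquad\partial_sW_t(y,0)=-2\pi i\,\Ei(4\pi|t|y)e^{2\pi|t|y}.
\end{equation}

\subsection{The Fermat quartic}\label{subsec:fermat}
Here $K=\Q(i)$. Let $\alpha_0$ run over the Gaussian integers with real part $\equiv1\bmod4$ and even imaginary part. We have the classical expansions
\begin{align*}
\phi&:=\frac{\eta(2\tau)^8}{\eta(\tau)^2\eta(4\tau)^2}=\sum\alpha_0\,q^{|\alpha_0|^2/4}=:\sum a(m)q^{m/4},\qquad\eta^6=\sum\alpha_0^2\,q^{|\alpha_0|^2/4},\\
\vartheta&:=\frac{\eta(2\tau)^4}{\eta(4\tau)^2}=\sum_{l,m\in\Z}(-1)^lq^{l^2+m^2}=:\sum b(n)q^n.
\end{align*}

\begin{lemma}\label{lem:fermatsum}
We have $H_{\Gamma'}(i)=2\sum_{n\geq1}a(4n+1)b(n)F(4n+1)$.
\end{lemma}
\begin{proof}
At $z=i$ we have $2\alpha=(a+d)+i(c-b)$ and $2\beta=(d-a)+i(b+c)$. So the elements of $\Gamma'$ correspond to the pairs $\beta=2(l+im)$, $\alpha=(-1)^l\alpha_0$ with $|\alpha_0|^2=4(l^2+m^2)+1$. The trace is $2\Re\alpha$, and the set of $\alpha_0$ is stable under conjugation.
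\end{proof}

The group $\Gamma_0(4)$ is generated by $-1$, $T$ and $T'=\mat10{-4}1$. Under $(T,T')$, the forms $\phi$, $\eta^6$ and $\vartheta$ have multipliers $(i,i)$, $(i,1)$ and $(1,i)$. The character $\upsilon(\gamma)=\chi_4(d)i^{cd/4}$ takes the values $(1,-i)$. Define
\[
E(\tau,s)=\sum_{\gamma\in\pm\langle T\rangle\backslash\Gamma_0(4)}\overline{\upsilon(\gamma)}\,(c\tau+d)^{-1}\Im(\gamma\tau)^s.
\]
Then $\phi E$ transforms like $\eta^6$, and $\vartheta$ has character $\bar\upsilon$.

\begin{lemma}\label{lem:eisenstein}
We have $E(\tau,0)=0$. For some constants $e_n$, the derivative $\mathcal{E}=\partial_sE(\tau,0)$ is
\[
\mathcal{E}=2\log(4y)+\kappa_K+\sum_{n\geq1}e_nq^n-2\sum_{n\geq1}b(n)\Ei(4\pi ny)q^{-n}.
\]
\end{lemma}
\begin{proof}
The character $\upsilon$ is nontrivial on the unipotent stabilizers of the cusps $0$ and $1/2$. So $E$ has a constant term only at $\infty$, say $y^s+\Psi(s)y^{-s}$. By the general theory \cite{Roelcke}, $E$ is holomorphic at $s=0$ and $E(\tau,s)=\Psi(s)E(\tau,-s)$.

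For $c=4m$, the sum of $\chi_4(d)i^{-md}$ over $d\in(\Z/c)^\times$ is $-2i\chi_4(m)\varphi(m)$, where $\varphi$ is Euler's function. Hence
\[
\Psi(s)=-\frac{2\sqrt\pi\,\Gamma(s+\frac12)}{4^{1+2s}\,\Gamma(s+1)}\cdot\frac{L(2s,\chi_4)}{L(1+2s,\chi_4)}=-16^{-s}\frac{\Lambda(1-2s)}{\Lambda(1+2s)}.
\]
Thus $\Psi(0)=-1$, so $E(\tau,0)=0$. This also gives the constant term of $\mathcal{E}$.

The function $\mathcal{E}$ is harmonic of weight $1$ and has moderate growth. It therefore has an expansion of the stated shape, with some constants $e_{-n}$ in place of $-2b(n)$. Then
\[
2iy\,\overline{\partial_{\bar\tau}\mathcal{E}}=2-\sum_{n\geq1}\bar e_{-n}q^n
\]
is a holomorphic form of weight $1$ and character $\bar\upsilon$. The only zeros of $\vartheta$ are at the cusps $0$ and $1/2$, and they have order $1/4$. So the quotient of this form by $\vartheta$ has no poles, and it is the constant $2$.
\end{proof}

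\begin{proof}[Proof of Theorem \ref{thm:fermat}]
Put $R=\langle\phi\mathcal{E},\eta^6\rangle/\langle\eta^6,\eta^6\rangle$, with both products taken over $\Gamma_0(4)$. The form $\eta^6$ has orders $1/4,1,1/4$ at the cusps $\infty,0,1/2$, so it spans its space of cusp forms. We apply Lemma \ref{lem:projection} with $\delta=1/4$, and then Lemmas \ref{lem:fermatsum} and \ref{lem:eisenstein}, to get
\[
R=2-4\log(\pi\eta(i)^4)-H_{\Gamma'}(i).
\]
We have $\theta_3(i)=\sqrt2\,\eta(i)$ and $|1728|_2=2^{-6}$. So Proposition \ref{prop:green} and Theorem \ref{thm:potential} give
\begin{equation}\label{eq:Rfermat}
R=\tfrac13U(1728)-2\log2=\tfrac43h(C_{1728}).
\end{equation}

On the other hand, unfolding the Eisenstein series gives
\[
\langle\phi E(\cdot,s),\eta^6\rangle=\frac{\Gamma(s+2)}{\pi^{s+2}}\sum_m\frac{a(m)c(m)}{m^{s+2}}=\frac{\Gamma(s+2)}{\pi^{s+2}}\cdot\frac{L(\psi^3,s+2)L(\psi,s+1)}{L(2s+1,\chi_4)}.
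\]
Since $\phi(\tau)=\eta(2\tau)^3\theta_3(2\tau)$, the substitution $\lambda=\lambda(2iy)$ and \eqref{eq:classical} give
\[
L(\psi,1)=\frac\pi2\int_0^\infty\phi(iy)\,dy=\frac18\int_0^1(\lambda(1-\lambda))^{-3/4}d\lambda=\frac\Omega2.
\]
In particular, the vanishing of $E(\tau,0)$ recovers the fact that $L(\psi^3,2)=0$. We have $L(1,\chi_4)=\pi/4$, and $\langle\eta^6,\eta^6\rangle_{\Gamma_0(4)}=\Omega^4/\pi^4$ by \eqref{eq:norm}. Differentiating at $s=0$ therefore gives $R=2\pi L'(\psi^3,2)/\Omega^3$. Now compare with \eqref{eq:Rfermat}.
\end{proof}

\subsection{The curves $C_{j(\O)}$}\label{subsec:heegner}
Now $K=\Q(\sqrt{-p})$ with $p\equiv7\bmod8$. Put $\fd=\sqrt{-p}\,\O$, and let $\rho(n)=\sum_{d\mid n}\chi_K(d)$ be the number of ideals of norm $n$. Put $\rho^*(n)=2\rho(n)$ if $p\mid n$, and $\rho^*(n)=\rho(n)$ otherwise. For $n\in\Z$, let
\[
X_n=\{\alpha\in1+4\fd^{-1}:\N\alpha=1+16n/p\}.
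\]
An element of $1+4\fd^{-1}$ has trace $\equiv2\bmod4$, so its real part is at least $1$ in absolute value. Hence $X_n$ is empty for $n<0$, and $X_0=\{1\}$.

\begin{lemma}\label{lem:heegnersum}
We have $\sum_{[\fa]}H_{\Gamma(4)}(z_\fa)=2\sum_{n\geq1}\sum_{\alpha\in X_n}\rho^*(n)\,\alpha\,F(\N\alpha)$.
\end{lemma}
\begin{proof}
Take $\fa$ prime to $p$. The map $\zeta\mapsto\alpha\zeta+\beta\bar\zeta$ preserves $\fa$ if and only if $\alpha\in\fd^{-1}$, $\beta\in\fd^{-1}\fa\bar\fa^{-1}$ and $\alpha+\beta$ is integral at $p$. So the nontrivial elements of $\Gamma(4)$ correspond to the pairs with $\alpha\in X_n$ for some $n\geq1$, with $\beta\in4\fd^{-1}\fa\bar\fa^{-1}$ of norm $16n/p$, and with $\alpha+\beta$ integral at $p$.

Fix $\alpha\in X_n$. The pairs $\pm\beta$ of the required norm correspond to the integral ideals of norm $n$ in the class $[\fa]^{-2}$. As $\N\alpha-\N\beta=1$, at least one of $\alpha\pm\beta$ is integral at $p$, and both are exactly when $p\mid n$. Since $h_K$ is odd, summing over $[\fa]$ gives $\rho^*(n)$ choices of $\beta$. Finally, $X_n$ is stable under conjugation.
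\end{proof}

We view $\varepsilon$ as a function on $\O_\fp=\Z_2$, extended by zero, and set
\[
\theta=\frac12\sum_{\alpha\in\O}\varepsilon(\alpha)\alpha q^{\N\alpha}=\frac1{h_K}\sum_\chi\sum_\fb\chi(\fb)q^{\N\fb},\qquad\theta^*=\frac12\sum_{\alpha\in\fd^{-1}}\varepsilon(\alpha)\alpha q^{\N\alpha}.
\]
Then $\theta$ is a cusp form of weight $2$, level $4p$ and character $\chi_4\chi_K$. Choose $b$ such that $p$ divides $d=1+16b$, and put $\gamma_0=\mat1b{16}d$.

\begin{lemma}\label{lem:theta}
We have $\theta|_2\gamma_0=-ip^{-1/2}\theta^*$.
\end{lemma}
\begin{proof}
Write $\tau/(16\tau+1)=\frac1{16}-\frac1{16(16\tau+1)}$ and apply Poisson summation on the cosets of $16\O$. This gives
\[
\theta|_2\mat10{16}1=\frac{i}{2\sqrt p}\sum_{\alpha\in\fd^{-1}}\alpha q^{\N\alpha}\,e\Big(\frac{\N\alpha}{16}\Big)\cdot\frac1{16}\sum_{\zeta\in\O/16}\varepsilon(\zeta)\,e\Big(\frac{\N\zeta+\tr(\alpha\bar\zeta)}{16}\Big).
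\]
In the inner sum we may replace $\alpha$ by $d\alpha\in\O$ and complete the square. Under $\O/16\simeq(\Z/16)^2$, the norm is $\zeta_1\zeta_2$ and $\varepsilon$ depends only on $\zeta_1$. So the inner sum is $-16\varepsilon(\alpha)e(-d^2\N\alpha/16)$. After $\tau\mapsto\tau+b$, the total phase is $e(-bd\,\N\alpha)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:heegner}]
For $p\mid M$, let
\[
E_M(\tau,s)=\sum_{\gamma\in\pm\langle T\rangle\backslash\Gamma_0(M)}\chi_K(d)(c\tau+d)^{-1}\Im(\gamma\tau)^s,
\]
and put $E^*(\tau,s)=-i\sqrt p\,\tau^{-1}E_p(-1/\tau,s)$. Let $G(\tau,s)$ be the trace of $\theta(\tau)E_p(16\tau,s)$ from level $16p$ to level $16$, in weight $3$ and character $\chi_4$. Coset representatives are $1$ and the $\gamma_0T^l$ with $l\bmod p$. Lemma \ref{lem:theta} gives
\begin{equation}\label{eq:trace}
G(\tau,s)=\theta(\tau)E_p(16\tau,s)+\frac1p\sum_{l\bmod p}\theta^*(\tau+l)E^*(16(\tau+l),s).
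\end{equation}
Rescaling $\tau$ by $4$ identifies $S_3(\Gamma_0(16),\chi_4)$ with $S_3(\Gamma(4))$. So this space is spanned by $f$, and \eqref{eq:norm} gives $\langle f,f\rangle=\Omega^4/16\pi^4$. We compute $R=\langle\partial_sG(\cdot,0),f\rangle/\langle f,f\rangle$ in two ways.

First we use Fourier coefficients. By Poisson summation,
\begin{align*}
E_p&=y^s+\frac{i\,p^{-1/2-2s}}{L(1+2s,\chi_K)}\sum_{n\neq0}\Big(\sum_{0<m\mid n}\chi_K(n/m)m^{-2s}\Big)W_n(y,s)\,e(nx),\\
E^*&=-\frac{\Lambda(1-2s)}{\Lambda(1+2s)}y^{-s}-\frac{i\,p^{-1/2}}{L(1+2s,\chi_K)}\sum_{n\neq0}\Big(\sum_{0<m\mid n}\chi_K(m)m^{-2s}\Big)W_{n/p}(y,s)\,e(nx/p).
\end{align*}
Let $A_n(y,s)$ be the coefficient of $e(-nx/p)$ in $E_p+E^*$. We have $L(1,\chi_K)=\pi h_K/\sqrt p$ and $\chi_K(-1)=-1$. So \eqref{eq:whittaker} shows that $A_n(y,0)=0$ for $n\geq0$, and that
\[
\partial_sA_0(y,0)=2\log y+\kappa_K,\qquad\partial_sA_n(y,0)=-\frac2{h_K}\rho^*(n)\Ei(4\pi ny/p)e^{2\pi ny/p}\quad(n\geq1).
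\]
If $\alpha\in\fd^{-1}$ has norm $1+16n/p$, then exactly one of $\pm\alpha$ lies in $X_n$, and it has $\varepsilon=1$. Moreover $\alpha\in\O$ exactly when $p\mid n$. So the coefficient of $e(x)$ in \eqref{eq:trace} is
\[
\sum_{n\geq0}\sum_{\alpha\in X_n}\alpha\,e^{-2\pi y\N\alpha}A_n(16y,s).
\]
Apply Lemma \ref{lem:projection} with $\delta=1$. It shows that $\langle G(\cdot,0),f\rangle=0$. Together with Lemma \ref{lem:heegnersum} and Proposition \ref{prop:green}, it also gives
\[
R=\frac1{h_K}\sum_{[\fa]}\Big(2-4\log\big(\pi\Im(z_\fa)|\eta(z_\fa)|^4\big)-H_{\Gamma(4)}(z_\fa)\Big)=\frac1{6h_K}\sum_{[\fa]}U(z_\fa).
\]
The numbers $j(z_\fa)$ are the conjugates of the algebraic integer $j=j(\O)$. As $2$ splits in $K$, the corresponding elliptic curves are ordinary above $2$, so $|j|_v=1$ for $v\mid2$. By Theorem \ref{thm:potential},
\begin{equation}\label{eq:Rheegner}
R=\tfrac23h(C_j).
\end{equation}

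Second we unfold. Separating odd and even $d$ in the sum over all pairs $(c,d)$ gives
\[
(1-2^{-1-2s})E_{16p}(\tau,s)=16^{-s}E_p(16\tau,s)-2^{-1-5s}E_p(8\tau,s).
\]
The space $S_3(\Gamma_0(8),\chi_4)$ is zero, since a nonzero form in it would give two independent forms of level $16$. So $f$ is orthogonal to $\theta(\tau)E_p(8\tau,s)$, which has level $8p$. Therefore
\begin{align*}
\langle G(\cdot,s),f\rangle&=16^s(1-2^{-1-2s})\langle\theta E_{16p}(\cdot,s),f\rangle_{\Gamma_0(16p)}\\
&=\frac{16^s\,\Gamma(s+2)}{(4\pi)^{s+2}\,h_K\,L(1+2s,\chi_K)}\sum_\chi L(f,\chi,s+2).
\end{align*}
The left side vanishes at $s=0$, hence so does the sum. Differentiating gives
\[
R=\frac{\pi\sqrt p}{h_K^2\Omega^4}\sum_\chi L'(f,\chi,2),
\]
and the theorem follows from \eqref{eq:Rheegner}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nonvanishing}]
The height in Theorem \ref{thm:heegner} is positive by Theorem \ref{thm:potential}.
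\end{proof}

\end{document}
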